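\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem*{theoremaprime}{Theorem A$'$}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\m}{\mathfrak m}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\operatorname{D}}
\renewcommand{\H}{\operatorname{H}}
\newcommand{\h}{\operatorname{h}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\lotimes}{\otimes^{\sf L}}
\newcommand{\susp}{\mathsf{\Sigma}}

\title[Detecting an unbounded cotangent complex]{Every module detects an unbounded cotangent complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R\to S$ be a local homomorphism of noetherian rings containing $\Q$, not assumed to have finite flat dimension. We prove that if Andr\'e-Quillen homology, or cohomology, vanishes in high degrees for one non-zero finitely generated module of coefficients, then it does so for the residue field. In the finite type case this means that the cotangent complex is perfect. When there is no such vanishing the growth is exponential, at a rate which is the same for all non-zero coefficients of finite length.

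The proof compares two estimates. If a minimal free complex has homology of smaller growth rate than its ranks, then its Poincar\'e series blows up at least as fast as a simple pole. The Poincar\'e series of a cotangent complex blows up no faster than a power of a logarithm.
\end{abstract}

\maketitle

The conormal module of a surjection $\varphi\colon R\to S$ is the first homology of the cotangent complex $L_\varphi$, and several theorems say that this complex cannot be small unless most of it is zero. Avramov proved Quillen's conjecture that a map of finite flat dimension is locally a complete intersection when $L_\varphi$ has finite flat dimension \cite{Av99}. Briggs drew the same conclusion from the finite projective dimension of the conormal module \cite{Br}. Briggs and Iyengar drew it from the vanishing of a single Andr\'e-Quillen homology functor $\D_n(S/R;-)$ with $n\geq1$ \cite{BI}.

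Two restrictions run through this work. The first is that $\varphi$ has finite flat dimension. For arbitrary maps Quillen conjectured that if the flat dimension of $L_\varphi$ is finite, then it is at most two \cite{Qu}. Avramov and Iyengar proved this for algebra retracts \cite{AI}, and Sch\"urg has recently proved it in positive characteristic \cite{Sc}.

The second restriction is that $L_\varphi$ is tested against all modules, or against residue fields. The invariants met in practice, such as the tangent cohomology $\D^n(S/R;S)$, have other coefficients. Their vanishing has no formal consequence for the size of $L_\varphi$, since an infinite minimal complex can have bounded homology. Herzog conjectured that a quotient of a regular local ring whose cotangent complex has bounded homology is a complete intersection. He proved this in characteristic zero when all modules have rational Poincar\'e series \cite{He}.

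Our main result is free of both restrictions.

\begin{theorema}\label{A}
Let $R\to S$ be a local homomorphism of noetherian local rings containing $\Q$, and let $k$ be the residue field of $S$. Suppose that some finitely generated $S$-module $M\neq 0$ satisfies
\[
\D_n(S/R;M)=0\ \text{ for all } n\gg0\qquad\text{or}\qquad \D^n(S/R;M)=0\ \text{ for all } n\gg0.
\]
Then $\D_n(S/R;k)=0$ for all $n\gg0$.
\end{theorema}

In geometric language:

\begin{theoremaprime}
Let $f\colon X\to Y$ be a finite type morphism of noetherian $\Q$-schemes and let $\mathcal M$ be a coherent sheaf on $X$. If $L_f\lotimes\mathcal M$ or $\mathsf R\mathcal Hom(L_f,\mathcal M)$ has bounded cohomology, then $L_f$ is perfect at every point of the support of $\mathcal M$.
\end{theoremaprime}

For maps of finite flat dimension, Avramov's theorem turns the conclusion into the complete intersection property. Thus a variety in characteristic zero with only finitely many non-zero tangent cohomology sheaves is locally a complete intersection. The homological half of Theorem \ref{A}, with $R$ regular and $M=S$, is Herzog's conjecture in characteristic zero.

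We obtain Theorem \ref{A} from a dichotomy for the growth of the cotangent complex. In its statement lengths are allowed to be infinite.

\begin{theorema}\label{B}
Let $R\to S$ be a local homomorphism of noetherian local rings containing $\Q$. Exactly one of the following holds.
\begin{enumerate}
\item $\D_n(S/R;k)=0$ for all $n\gg0$.
\item There is a real number $\kappa>1$ such that for every finitely generated $S$-module $M\neq0$ both
\[
\limsup_n\sqrt[n]{\len\D_n(S/R;M)}\quad\text{and}\quad\limsup_n\sqrt[n]{\len\D^n(S/R;M)}
\]
are at least $\kappa$, and both equal $\kappa$ when $M$ has finite length.
\end{enumerate}
\end{theorema}

In particular no cotangent complex in characteristic zero is infinite with bounded, polynomial or intermediate growth. For finite flat dimension and $M=k$, exponential growth is due to Avramov \cite{Av99}. The theorems have limits: they do not cover positive residue characteristic, and they do not bound the amplitude of a perfect cotangent complex, so they do not decide Quillen's conjecture.

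The strategy descends from Herzog's, who played the rationality of Poincar\'e series against the behaviour of the deviations. Rationality fails in general. We replace it by an estimate, Theorem \ref{pole}, that holds over every local ring and that is proved by tensoring repeatedly with averages of truncated complexes.

That argument has several antecedents. It terminates for the reason that sequences of Tor-independent modules have bounded length, as shown by Gerko \cite{Ge} and by Altmann and Sather-Wagstaff \cite{AS}. The functions which carry it are variants of the rank functions of Chuang and Lazarev \cite{CL}. Averaging over syzygies is also used in the recent preprint \cite{Bass}, which announces solutions to problems of Avramov on complexity and curvature. We need Theorem \ref{pole} as a tool, and claim no priority for what it says about resolutions of modules. A comparison of growth rates for free and based loop spaces, related to the absolute case of Theorem \ref{B}, appears in \cite{Loop}.

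\subsection*{Outline}
Section \ref{prelim} collects the results we quote. Section \ref{small} bounds the Poincar\'e series of a complex with small homology, in any characteristic. Section \ref{size} estimates the cotangent complex of an arbitrary surjection, and Briggs' criterion for radical elements of the homotopy Lie algebra is used there to exclude subexponential growth. The theorems above are deduced in Section \ref{test}.

\section{Preliminaries}\label{prelim}

All rings are commutative and noetherian. For background on dg algebras we refer to \cite{Av98}.

\subsection{Series and complexes}
Let $S$ be a local ring with maximal ideal $\m_S$ and residue field $k$. A \emph{minimal complex} is a bounded below complex $G$ of finitely generated free $S$-modules with $\partial G\subseteq\m_SG$. Its Poincar\'e series is $P_G(t)=\sum_n(\rank G_n)t^n$. We write $G_{<m}$ for the subcomplex in degrees less than $m$, and $G_{\geq m}$ for the quotient. The differential $G_m\to G_{m-1}$ defines a chain map
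\[
\delta_m\colon G_{\geq m}\to\susp G_{<m},
\]
which induces the connecting homomorphism and satisfies $\delta_m\otimes k=0$.

For a complex $C$ we set $\h_C(t)=\sum_n\len\H_n(C)\,t^n$. We say that $C$ has \emph{finite length} if its total homology does. In that case $C$ is built from finitely many shifts of $k$ by exact triangles. The sign $\preceq$ denotes coefficientwise inequality. Series with non-negative coefficients are evaluated at positive real numbers, the value $\infty$ being allowed.

\subsection{Minimal models}\label{models}
A surjective local homomorphism $\varphi\colon R\to S$ has a minimal model $A=R[X]\to S$. Here $X$ has finitely many variables in each positive degree, and the differential of $k[X]=k\otimes_RA$ is decomposable. The dg algebra $k[X]$ has homology $\operatorname{Tor}^R(S,k)$, so $\h_{k[X]}$ is the Poincar\'e series $P^R_S$ of the $R$-module $S$. As in \cite{Br} we put
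\[
A_{(n)}=R[X_{<n}]\qquad\text{and}\qquad A^{(n)}=A/(\m_R,X_{<n})=k[X_{\geq n}].
\]

Suppose that $R$ contains $\Q$. Then $L_\varphi$ is represented by the minimal complex $S\otimes_A\Omega_{A/R}$, which has a basis indexed by $X$. Hence $\D_*(S/R;k)$ is the space $kX$ of indecomposables of $k[X]$, naturally with respect to maps of models \cite{Qu,AH}. The acyclic closure of $k$ over $R$ is a minimal model $R[Z]$ for $R\to k$. It is also the minimal free resolution of $k$, so $k[Z]$ has zero differential \cite[\S6.3]{Av98}.

\subsection{The homotopy Lie algebra}\label{lie}
Let $\psi\colon Q\to S$ be a surjective local homomorphism of finite projective dimension, with minimal model $B=Q[Y]$. Its homotopy Lie algebra $\pi^*(\psi)$ is the graded dual of $\susp kY$. An element $z$ of it is thus a chain map from $\Omega_{B/Q}$ to a shift of $k$. We use three facts.
\begin{enumerate}
\item\label{wcat} There is an integer $p\geq2$ such that, for every $n\geq2$, any product of $p$ classes of positive degree in $\H(B^{(n)})$ is zero. This is the local algebra form of the mapping theorem of F\'elix and Halperin; see \cite{AH}, \cite[\S7.2]{Av98} and the finiteness of the weak category in \cite{AI}.
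\item\label{rad} The radical of $\pi^*(\psi)$ is finite dimensional \cite{FHJLT}; see also \cite[\S2]{Br}.
\item\label{crit} Let $\theta_z\colon\Omega_{B/Q}\to\m_B$ be the image of $z$ under the connecting map of $0\to\m_B\to B\to k\to0$. If $\theta_z$ is homotopic to a map with image in the ideal $(\m_Q,Y_{<n})$ for some $n$, then $z$ is in the radical \cite[Construction 2.3 and Lemma 2.5]{Br}.
\end{enumerate}

\section{Complexes with small homology}\label{small}

In this section $S$ is any local ring and $\rho$ is a fixed positive real number. A Laurent series with non-negative coefficients is called \emph{tame} if it converges at some $t>\rho$.

\begin{theorem}\label{pole}
Let $W$ be a complex of finite length with $\H(W)\neq0$. Let $F$ be a minimal complex in non-negative degrees such that $P_F(t)<\infty$ for $0<t<\rho$ and $\h_{F\otimes W}$ is tame. Then, as $t$ increases to $\rho$:
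\begin{enumerate}
\item $P_F(t)=O\big((\rho-t)^{-q}\big)$ for some integer $q$;
\item if $\rho$ is the radius of convergence of $P_F$, then $P_F(t)\geq c/(\rho-t)$ for some $c>0$.
\end{enumerate}
\end{theorem}

The proof replaces $W$ by limits of weighted sums of complexes. We record such a limit only through the lengths that it measures.

\begin{definition}
A \emph{gauge} $\gamma$ assigns to each chain map $f\colon G\to G'$ of minimal complexes a Laurent series $\gamma(f)$ with non-negative real coefficients, depending only on the isomorphism class of $f$. We write $\gamma(G)$ for $\gamma(\mathrm{id}_G)$. The following must hold for all $f$, all minimal complexes $E$, and all $m$, with $\delta_m$ the map attached to $E$.
\begin{enumerate}[(G1)]
\item $\gamma(\susp f)=t\gamma(f)$, and $\gamma(f)\preceq\gamma(G)$, and $\gamma(f)\preceq\gamma(G')$.
\item $\gamma(E\otimes G)\preceq P_E\,\gamma(G)$.
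\item $\gamma(E_{\geq m}\otimes f)\preceq\gamma(\delta_m\otimes f)+\gamma(E\otimes G')$, and\\
$\gamma(E_{<m}\otimes G)\preceq t^{-1}\gamma(\delta_m\otimes G)+\gamma(E\otimes G)$.
\item $\gamma(S)$ is a tame power series. If $G_{<0}=0$, then the constant term of $\gamma(G)$ is at least $\rank G_0$.
\item There is an integer $q$ such that $\gamma(f_1\otimes\dots\otimes f_q)=0$ whenever each $f_i$ has a bounded target and $f_i\otimes k=0$.
\end{enumerate}
The least such $q$ is the \emph{level} of $\gamma$. It is positive by (G4), an empty tensor product being $\mathrm{id}_S$.
\end{definition}

\begin{lemma}\label{omega}
If $W$ has finite length, $W_{<0}=0$ and $\H_0(W)\neq0$, then
\[
\omega(f)=\sum_n\len\big(\operatorname{im}\H_n(f\otimes W)\big)\,t^n
\]
is a gauge.
\end{lemma}

\begin{proof}
(G1) is clear, and (G2) follows by filtering $E$ by its truncations. (G3) follows from the long exact sequence of $0\to E_{<m}\to E\to E_{\geq m}\to0$, tensored with $G'\otimes W$ or with $G\otimes W$. For (G4), note that $\H_0(G\otimes W)=\H_0(G)\otimes\H_0(W)$ maps onto $G_0\otimes k$.

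For (G5) we show that $\H(f_1\otimes\dots\otimes f_q\otimes W)=0$ for any complex $W$ of total homology length $q\geq1$ and any maps $f_i\colon G_i\to G_i'$ with $f_i\otimes k=0$. This is clear if $q=1$. Otherwise choose a triangle $W'\to W\to\susp^jk\to$ in which $W'$ has total homology length $q-1$. Since $f_1\otimes k=0$, applying $f_1$ carries every homology class into the image of $\H(G_1'\otimes G_2\otimes\dots\otimes G_q\otimes W')$. By induction this image is killed by $(G_1'\otimes f_2)\otimes f_3\otimes\dots\otimes f_q$.
\end{proof}

For a gauge $\gamma$ and a real number $t>0$ we set
\[
\lambda_\gamma(t)=\inf_E\frac{\gamma(E)(t)}{P_E(t)},
\]
where $E$ runs over the non-zero minimal complexes with $P_E(t)<\infty$. The main step is to lower the level whenever this function gets close to zero near $\rho$.

\begin{lemma}\label{twist}
Let $\gamma$ be a gauge, let $t_s\to\rho$ be a sequence of positive numbers, and let $E^s$ be non-zero minimal complexes with $p_s=P_{E^s}(t_s)<\infty$. Call a minimal complex $G$ \emph{negligible} if $\gamma(E^s\otimes G)(t_s)/p_s\to0$. If $S$ is negligible, then there is a gauge $\gamma'$ of smaller level than $\gamma$ such that
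\begin{enumerate}
\item $\gamma'(G)\preceq\gamma(G)/(1-t/\rho)$ for all $G$;
\item $\gamma'(G)$ is tame if $G$ is negligible and $\gamma(G)$ is tame;
\item $\lambda_\gamma(t)\leq(1-t/\rho)\,\gamma'(S)(t)$ for $0<t<\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\colon G\to G'$ put
\[
\gamma^s(f)=\frac1{p_s}\sum_{m\in\mathbb Z}t_s^m\,t^{-m}\,\gamma(E^s_{\geq m}\otimes f).
\]
Collecting powers of $t$ gives the identity
\begin{equation}\label{geom}
\frac1{p_s}\sum_{m}t_s^m\,t^{-m}P_{E^s_{\geq m}}(t)=\frac1{1-t/t_s}.
\end{equation}
By (G1) and (G2) it follows that
\begin{equation}\label{dom}
\gamma^s(f)\preceq\gamma(G)/(1-t/t_s).
\end{equation}
So each coefficient of $\gamma^s(f)$ is finite and bounded in $s$. Let $\gamma'(f)$ be the coefficientwise limit along a fixed non-principal ultrafilter. Then (1) holds.

Conditions (G1)--(G3) pass to $\gamma^s$ by the symmetry of the tensor product. They pass to the limit because each coefficient inequality has finitely many terms. If $G_{<0}=0$, then (G4) for $\gamma$ shows that the constant term of $\gamma^s(G)$ is at least
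\[
p_s^{-1}\sum_mt_s^m\rank E^s_m\cdot\rank G_0=\rank G_0.
\]

Now suppose that $G'$ is negligible. The coefficient of $t^n$ in the series $p_s^{-1}\sum_mt_s^mt^{-m}\gamma(E^s\otimes G')$ is $t_s^{-n}\gamma(E^s\otimes G')(t_s)/p_s$, and this tends to zero. Therefore (G3) gives
\begin{equation}\label{key}
\gamma'(f)\preceq\lim_s\frac1{p_s}\sum_mt_s^m\,t^{-m}\,\gamma(\delta_m\otimes f),
\end{equation}
where $\delta_m$ is the map attached to $E^s$.

To prove (2), take $f=\mathrm{id}_G$ in \eqref{key} and use $\gamma(\delta_m\otimes G)\preceq tP_{E^s_{<m}}\gamma(G)$. Writing subscripts for coefficients, we find
\[
\gamma'_n(G)\leq\lim_s\frac1{p_s}\sum_{j<m}t_s^m(\rank E^s_j)\,\gamma_{n+m-1-j}(G)=\lim_s\sum_{i\geq0}t_s^{i+1}\gamma_{n+i}(G).
\]
If $\gamma_n(G)=O(r^{-n})$ with $r>\rho$, then the right side is $O(r^{-n})$ as well. This proves (2), and the case $G=S$ completes the verification of (G4).

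Let $q$ be the level of $\gamma$, and let $f=f_1\otimes\dots\otimes f_{q-1}$ with the $f_i$ as in (G5). The target of $f$ is bounded, so it is negligible by (G2). We have $\gamma(\delta_m\otimes f)=0$, because $\delta_m$ has a bounded target and $\delta_m\otimes k=0$. Thus $\gamma'(f)=0$ by \eqref{key}. Hence $\gamma'$ is a gauge of level less than $q$.

Finally fix $t<\rho$. Once $t_s>t$, the definition of $\lambda_\gamma$ and \eqref{geom} give $\gamma^s(S)(t)\geq\lambda_\gamma(t)/(1-t/t_s)$. By \eqref{dom}, for large $s$ the series $\gamma^s(S)$ are dominated by one series that converges at $t$. So their values at $t$ tend to $\gamma'(S)(t)$ along the ultrafilter, and (3) follows.
\end{proof}

Observe that if $\lambda_\gamma(t_s)\to0$ for some sequence $t_s\to\rho$, then complexes $E^s$ can be chosen so that the lemma applies. The next result provides such a sequence.

\begin{lemma}\label{zero}
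Let $F$ be a minimal complex in non-negative degrees such that $P_F$ has radius of convergence $\rho$. If $\gamma$ is a gauge and $\gamma(F)$ is tame, then $\lambda_\gamma(t_s)\to0$ for some sequence $t_s$ decreasing to $\rho$.
\end{lemma}

\begin{proof}
If not, there are $r>\rho$ and $c>0$ such that $\gamma(S)$ and $\gamma(F)$ converge at $r$, and $\lambda_\gamma\geq c$ on $(\rho,r]$. Put $\epsilon_i=\sum_{n\geq i}\gamma_n(S)r^n$ and choose $l\geq1$ with $\epsilon_l\leq c/3$. Fix $t$ in $(\rho,r]$ and put $\sigma_m=P_{F_{<m}}(t)$. Then $\sigma_m\to\infty$ and $\limsup\sqrt[m]{\sigma_m}=t/\rho$.

By (G1) and (G2), the series $\gamma(\delta_m)$ has no terms of degree less than $m$ and is dominated by $tP_{F_{<m}}\gamma(S)$. So the second inequality in (G3) yields
\begin{align*}
c\,\sigma_m\leq\gamma(F_{<m})(t)&\leq\gamma(F)(r)+\sum_{j<m}(\rank F_j)\,t^j\epsilon_{m-1-j}\\
&\leq\gamma(F)(r)+\epsilon_l\sigma_m+\epsilon_0(\sigma_m-\sigma_{m-l}).
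\end{align*}
For large $m$ this gives $\sigma_m\geq(1+c/3\epsilon_0)\,\sigma_{m-l}$. Hence $(t/\rho)^l\geq1+c/3\epsilon_0$. The numbers $l$, $c$ and $\epsilon_0$ do not depend on $t$, so this is false for $t$ near $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pole}]
After shifting and truncating $W$ we have the gauge $\omega$ of Lemma \ref{omega}, and $\omega(F)=\h_{F\otimes W}$ is tame. Below, $t$ is less than $\rho$ and sufficiently close to it.

(1) We claim that a gauge $\gamma$ of level at most $q$ satisfies $\lambda_\gamma(t)\geq c(\rho-t)^q$ for some $c>0$. This is clear if $\liminf_{t\uparrow\rho}\lambda_\gamma(t)>0$. Otherwise Lemma \ref{twist} gives a gauge $\gamma'$ of smaller level, and part (1) of that lemma shows $\lambda_\gamma(t)\geq(1-t/\rho)\lambda_{\gamma'}(t)$. The claim follows by induction on the level. Now use $P_F(t)\leq\omega(F)(t)/\lambda_\omega(t)$.

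(2) Among the gauges $\gamma$ with $\gamma(F)$ tame, choose one of least level. Put
\[
\mu(t)=\inf_E\frac{\gamma(E)(t)+\gamma(E\otimes F)(t)}{P_E(t)},
\]
the infimum being over the same complexes as for $\lambda_\gamma$. Suppose that $\mu(t_s)\to0$ for a sequence $t_s\to\rho$. Then we can choose the $E^s$ in Lemma \ref{twist} so that both $S$ and $F$ are negligible. This produces a gauge $\gamma'$ of smaller level with $\gamma'(F)$ tame, contrary to the choice of $\gamma$. Therefore $\mu(t)\geq c$ for some $c>0$.

By (G2) we have $\mu(t)\leq(1+P_F(t))\lambda_\gamma(t)$. By Lemma \ref{zero} and part (3) of Lemma \ref{twist}, there is a constant $C$ with $\lambda_\gamma(t)\leq C(\rho-t)$. Thus $1+P_F(t)\geq c/C(\rho-t)$, which proves the assertion.
\end{proof}

\section{The size of the cotangent complex}\label{size}

In this section $Q\to R\xrightarrow{\varphi}S$ are surjective local homomorphisms, where $Q$ is regular and contains $\Q$. Let $\psi\colon Q\to S$ be the composite. It has finite projective dimension, although $\varphi$ need not. We take minimal models
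\[
B=Q[Y]\to S,\qquad A=R[X]\to S,\qquad R[Z]\to k,
\]
and compatible maps of dg algebras $B\to A\to R[Z]$. We assume that $X$ is infinite, and put
\[
a_n=\dim_k\D_n(S/R;k)=\operatorname{card}X_n,\qquad a(t)=\sum a_nt^n.
\]
Let $\rho$ be the radius of convergence of $a(t)$. Then $\rho\leq1$. The Jacobi-Zariski sequence of $R\to S\to k$ bounds $a_n$ by the sum of a Betti number of $k$ over $R$ and one over $S$. These grow at most exponentially, so $\rho>0$.

Let $V\subseteq kX$ be the image of $kY$, and set $v(t)=\sum(\dim_kV_n)t^n$. We have
\begin{equation}\label{JZ}
\ker(kX\to kZ)\subseteq V.
\end{equation}
Indeed, $V$ is the kernel of the connecting map $\D_n(S/R;k)\to\D_{n-1}(R/Q;k)$, and by naturality this map factors through $\D_n(k/R;k)$.

We bound $V$ using the nilpotence in \ref{lie}(\ref{wcat}), and bound a complement of $V$ using the Betti numbers of $S$ over $R$. The first step adapts a counting argument from rational homotopy theory \cite{FH}. The integer $p$ is the one from \ref{lie}(\ref{wcat}). The letter $C$ stands for positive constants which may change from line to line.

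\begin{lemma}\label{count}
There is a constant $C$ such that, for all $n\geq2$ and $\rho/2\leq t<\rho$,
\[
\sum_{n\leq j<2n}(\dim_kV_j)\,t^j\leq C\,(1+a(t))^{1-1/p}.
\]
\end{lemma}

\begin{proof}
Choose variables $y_1,\dots,y_r$ in $Y$ that map to a basis of $\bigoplus_{n\leq j<2n}V_j$. There are no decomposable elements of degree less than $2n$ in $B^{(n)}$ or $A^{(n)}$. So the $y_i$ are cycles in $B^{(n)}$, and their images $x_i$ under $B^{(n)}\to A^{(n)}$ are independent linear forms. By \ref{lie}(\ref{wcat}), each product $x_{i_1}\cdots x_{i_p}$ with $i_1<\dots<i_p$ is a boundary in $A^{(n)}$.

Let $\mathfrak n$ be the augmentation ideal of $A^{(n)}$. The differential is decomposable, so it induces a map $\mathfrak n/\mathfrak n^p\to\mathfrak n/\mathfrak n^{p+1}$ of degree $-1$. The image of this map contains the products above, and they are linearly independent. Writing $w_i=t^{|x_i|}$, we obtain
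\[
t\sum_{i_1<\dots<i_p}w_{i_1}\cdots w_{i_p}\leq\sum_{0<j<p}a(t)^j\leq p\,(1+a(t))^{p-1}.
\]
Put $w=\sum w_i$. Each $w_i$ is at most $1$. So if $w\geq p$, choosing the indices one at a time shows that the sum on the left is at least $(w-p)^p/p!$. The lemma follows.
\end{proof}

\begin{lemma}\label{quotient}
After a change of variables there is a partition $X=X'\sqcup X''$ with $kX'\subseteq V$ such that, for $0<t<\rho$,
\[
\prod_{\substack{x\in X''\\ |x|\text{ odd}}}(1+t^{|x|})\prod_{\substack{x\in X''\\ |x|\text{ even}}}\frac1{1-t^{|x|}}\ \leq\ P^R_S(t)\prod_{x\in X'}\frac1{1-t^{|x|+1}}.
\]
Moreover $P^R_S(t)=O\big((\rho-t)^{-q}\big)$ for some $q$.
\end{lemma}

\begin{proof}
Choose $X'$ to be a basis of the kernel of $kX\to kZ$. It lies in $V$ by \eqref{JZ}. The map $g\colon k[X]\to k[Z]$ kills all boundaries, since $k[Z]$ has zero differential. The elements $g(X'')$ have independent linear parts, so they extend to a set of free generators of $k[Z]$. Sending the other generators to zero, we get a map of graded algebras $g'\colon k[X]\to k[X'']$ that fixes $X''$ and kills all boundaries. Replace each $x\in X'$ by $x-g'(x)$. Then $\ker g'=(X')$, so this ideal contains every boundary.

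List $X'$ as $x_1,x_2,\dots$ in order of degree. For degree reasons $\partial x_i$ lies in $(x_1,\dots,x_{i-1})$. So each $T_i=k[X]/(x_1,\dots,x_i)$ is a dg algebra, and $x_i$ is a cycle in $T_{i-1}$. Put $m=|x_i|$. The kernel of $T_{i-1}\to T_i$ is $\susp^mT_{i-1}$ if $m$ is even and $\susp^mT_i$ if $m$ is odd. In either case the long exact sequence gives
\[
\h_{T_i}\preceq\h_{T_{i-1}}/(1-t^{m+1}).
\]
We have $\h_{T_0}=P^R_S$. In any given range of degrees, $T_i$ eventually agrees with $k[X'']$ equipped with the zero differential. This proves the inequality.

The series $P^R_S=\h_{k[X]}$ is dominated by $\prod_{x\in X}(1-t^{|x|})^{-1}$, so it converges for $t<\rho$. Now apply Theorem \ref{pole}(1) over the ring $R$, with $F$ the minimal resolution of $S$ and $W$ the Koszul complex on generators of $\m_R$.
\end{proof}

The two lemmas combine to give the estimate that we set against Theorem \ref{pole}.

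\begin{theorem}\label{log}
As $t$ increases to $\rho$ we have $a(t)=O\big(\Lambda(t)^{2p}\big)$, where
\[
\Lambda(t)=1+\log\frac1{\rho-t}.
\]
\end{theorem}

\begin{proof}
We take logarithms in Lemma \ref{quotient}, using the inequalities
\[
\log(1+u)\geq u/2\quad(0\leq u\leq1),\qquad-\log(1-t^{m+1})\leq-t^m\log(1-t).
\]
Since $1-t\geq\rho-t$, we obtain
\begin{equation}\label{av}
a(t)\leq C\Lambda(t)\,(1+v(t))\qquad\text{for }\rho/2\leq t<\rho.
\end{equation}
Let $N\geq2$ and $t<s<\rho$. We bound the terms of $v(t)$ in degrees at most $N$ by applying Lemma \ref{count} with $n=2,4,8,\dots$, and we compare the remaining terms with $a(s)$. This gives
\begin{equation}\label{va}
v(t)\leq C\log N\cdot(1+a(t))^{1-1/p}+(t/s)^Na(s).
\end{equation}

We may assume that $a(t)$ is unbounded on $(0,\rho)$. Define $t_j$ by $a(t_j)=2^j$, and put $\eta_j=t_{j+1}-t_j$ and $l_j=\log(1/\eta_j)$. Then $t_j\to\rho$ and $\eta_j\to0$, and $\Lambda(t_j)\leq1+l_j$. Take $t=t_j$, $s=t_{j+1}$ and $N=\lceil\eta_j^{-2}\rceil$, so that $(t/s)^N\leq e^{-1/\eta_j}$. For large $j$, the inequalities \eqref{av} and \eqref{va} give
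\[
2^j\leq C\,l_j^2\,2^{j(1-1/p)}+C\,l_j\,e^{-1/\eta_j}\,2^j.
\]
The last term is eventually at most $2^{j-1}$. Hence $2^{j/p}\leq C\,l_j^2$, which says that $\eta_j\leq\exp(-c\,2^{j/2p})$ for some $c>0$. Summing,
\[
\rho-t_j=\sum_{i\geq j}\eta_i\leq C\exp(-c\,2^{j/2p}).
\]
So $2^j\leq C\Lambda(t_j)^{2p}$. For $t_j\leq t\leq t_{j+1}$ we have $a(t)\leq2^{j+1}$ and $\Lambda(t)\geq\Lambda(t_j)$, and the theorem follows.
\end{proof}

When $\rho=1$ this bound forces the cotangent complex to have many gaps. We show next that this cannot happen.

\begin{theorem}\label{exp}
The radius of convergence $\rho$ is less than $1$.
\end{theorem}

\begin{proof}
Suppose that $\rho=1$. If $a_m\neq0$ for all large $m$, then $a(t)\geq c/(1-t)$ near $1$, contrary to Theorem \ref{log}. So $a_m=0$ for infinitely many $m$. We derive a contradiction in three steps.

\emph{Step 1: $V$ is finite dimensional.} Put $L=S\otimes_A\Omega_{A/R}$. The dual of $\susp V$ is the subspace of $\pi^*(\psi)$ spanned by the composites $z\colon\Omega_{B/Q}\to L\to\susp^nk$. Given such a $z$, choose $m>n$ with $a_m=0$. Since $L_m=0$, the projection $L\to L_{<m}$ is a chain map, and $z$ factors through it.

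We now argue as in \cite[Lemma 2.6]{Br}. The complex $L_{<m}$ is perfect over $S$, so it is quasi-isomorphic to a semi-free dg $B$-module $P$ with a finite basis. Up to homotopy $z$ factors through $P$. By naturality of the connecting map, $\theta_z$ is homotopic to a composite $\Omega_{B/Q}\to P\to\m_B$. As $P$ is finitely generated, the image of this composite lies in $(\m_Q,Y_{<N})$ for some $N$. Thus $z$ is in the radical by \ref{lie}(\ref{crit}), and $V$ is finite dimensional by \ref{lie}(\ref{rad}).

\emph{Step 2: $X$ has finitely many variables of even degree.} The set $X'$ in Lemma \ref{quotient} is finite by Step 1. So the right side of the inequality in that lemma is $O((1-t)^{-r})$ for some $r$. It follows that $X''$ has at most $r$ variables of even degree.

\emph{Step 3: $X$ is finite.} Choose $n\geq2$ such that all variables of degree at least $n$ are odd, and list these variables as $x_1,x_2,\dots$ in order of degree. Let $\mathfrak p$ be a prime of $R$ minimal over $\ker\varphi$. Put
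\[
U_0=(A_{(n)})_{\mathfrak p}\qquad\text{and}\qquad U_i=U_{i-1}[x_i],
\]
and measure lengths over $R_{\mathfrak p}$. The homology of $(A_{(2)})_{\mathfrak p}$ is the Koszul homology of $(\ker\varphi)_{\mathfrak p}$, so it has finite length. Adjoining a variable of degree $m$ multiplies $\h$ by at most $(1-t^m)^{-1}$. Hence $\h_{U_0}(t)=O((1-t)^{-r})$ for some $r$.

Let $u_i$ be the class of $\partial x_i$ in $\H(U_{i-1})$. It has positive even degree, and there is an exact sequence
\[
0\to\H(U_{i-1})/(u_i)\to\H(U_i)\to\susp^{|x_i|}(0:u_i)\to0.
\]
Suppose that some $U_i$ has homology in odd degree, and let $j$ be the least odd degree that occurs for any $i$. Then every map $\H_j(U_{i-1})\to\H_j(U_i)$ is injective. This is impossible, because the colimit is $\H_j(A_{\mathfrak p})=0$.

So every $\H(U_i)$ is concentrated in even degrees. Since $|x_i|$ is odd, the exact sequence then forces $(0:u_i)=0$. Therefore
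\[
\h_{U_0}=\h_{U_i}\prod_{l\leq i}\frac1{1-t^{|u_l|}}\ \succeq\ \prod_{l\leq i}\frac1{1-t^{|u_l|}}.
\]
This shows that $i\leq r$. Thus $X$ is finite, contrary to our standing assumption.
\end{proof}

\section{Test modules}\label{test}

Now $\varphi\colon R\to S$ is any local homomorphism of rings containing $\Q$, and $k$ is the residue field of $S$. For a complex $W$ of $S$-modules we write
\[
\D_n(S/R;W)=\H_n(L_\varphi\lotimes_SW)\quad\text{and}\quad\D^n(S/R;W)=\operatorname{Ext}^n_S(L_\varphi,W).
\]
We also put
\[
\kappa(\varphi)=\limsup_n\sqrt[n]{\dim_k\D_n(S/R;k)}.
\]

\subsection{Coefficients of finite length}

\begin{theorem}\label{finite}
Either $\D_n(S/R;k)=0$ for all $n\gg0$, or $1<\kappa(\varphi)<\infty$. For every complex $W$ of finite length with $\H(W)\neq0$,
\[
\limsup_n\sqrt[n]{\len\D_n(S/R;W)}=\kappa(\varphi)=\limsup_n\sqrt[n]{\len\D^n(S/R;W)}.
\]
\end{theorem}

\begin{proof}
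The module $\D^n(S/R;W)$ is the Matlis dual of $\D_n(S/R;W^\vee)$, where $W^\vee$ is the Matlis dual of $W$. So it suffices to treat homology.

Take a Cohen factorisation $R\to R'\to\widehat S$ of $\varphi$ \cite{AFH}. Here $R'$ is a complete local ring, flat over $R$ with regular closed fibre, and $R'\to\widehat S$ is surjective. The natural map $\D_n(S/R;k)\to\D_n(\widehat S/R';k)$ is an isomorphism for $n\geq2$ \cite[\S1]{Av99}. Since $W$ is built from finitely many shifts of $k$, the corresponding map with coefficients in $W$ is an isomorphism for $n\gg0$. We may therefore assume that $\varphi$ is surjective and that $R$ is a quotient of a regular local ring containing $\Q$.

Represent $L_\varphi$ by the minimal complex $L$ of \ref{models}. If $L$ is bounded, then all three limits are zero. Otherwise we are in the setting of Section \ref{size}, with $P_L(t)=a(t)$ and $\kappa(\varphi)=1/\rho$. By Theorem \ref{exp} we have $1<\kappa(\varphi)<\infty$.

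Since $\h_{L\otimes W}\preceq P_L\h_W$, the radius of convergence of $\h_{L\otimes W}$ is at least $\rho$. If it were larger, Theorem \ref{pole}(2) would give $a(t)\geq c/(\rho-t)$ near $\rho$. This contradicts Theorem \ref{log}, so the radius is exactly $\rho$.
\end{proof}

\subsection{Finitely generated coefficients}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Suppose that $\D_n(S/R;k)\neq0$ for infinitely many $n$, and put $\kappa=\kappa(\varphi)$. Then $\kappa>1$ by Theorem \ref{finite}.

Let $M\neq0$ be finitely generated, and let $K$ be the Koszul complex on a set of $e$ generators of $\m_S$. The complex $W=M\otimes_SK$ has finite length, and $\H_0(W)=M/\m_SM$ is not zero. Filtering $K$ by its truncations gives
\begin{align*}
\len\D_n(S/R;W)&\leq\sum_{i=0}^e\binom ei\len\D_{n-i}(S/R;M),\\
\len\D^n(S/R;W)&\leq\sum_{i=0}^e\binom ei\len\D^{n+i}(S/R;M).
\end{align*}
By Theorem \ref{finite} the left sides grow at the rate $\kappa$. So both limits in Theorem \ref{B} are at least $\kappa$. When $M$ has finite length, they equal $\kappa$ by Theorem \ref{finite} with $W=M$. The two cases of Theorem \ref{B} exclude each other, as one sees by taking $M=k$.

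In case (2) of Theorem \ref{B} neither sequence vanishes eventually, and this proves Theorem \ref{A}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm A$'$}]
The complex $L_f$ is locally represented by a bounded below complex of finite free modules, so both hypotheses pass to stalks. At a point of the support of $\mathcal M$, Theorem \ref{A} shows that the minimal free resolution of the stalk of $L_f$ is bounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} H.~Altmann and S.~Sather-Wagstaff, \emph{On Gerko's strongly Tor-independent modules}, arXiv:2012.03361.

\bibitem{Av98} L.~L. Avramov, \emph{Infinite free resolutions}, Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.

\bibitem{Av99} L.~L. Avramov, \emph{Locally complete intersection homomorphisms and a conjecture of Quillen on the vanishing of cotangent homology}, Ann. of Math. (2) \textbf{150} (1999), 455--487.

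\bibitem{AFH} L.~L. Avramov, H.-B. Foxby and B.~Herzog, \emph{Structure of local homomorphisms}, J. Algebra \textbf{164} (1994), 124--145.

\bibitem{AH} L.~L. Avramov and S.~Halperin, \emph{On the non-vanishing of cotangent homology}, Comment. Math. Helv. \textbf{62} (1987), 169--184.

\bibitem{AI} L.~L. Avramov and S.~Iyengar, \emph{Andr\'e-Quillen homology of algebra retracts}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{36} (2003), 431--462.

\bibitem{Br} B.~Briggs, \emph{Vasconcelos' conjecture on the conormal module}, Invent. Math. \textbf{227} (2022), 415--428.

\bibitem{BI} B.~Briggs and S.~B. Iyengar, \emph{Rigidity properties of the cotangent complex}, J. Amer. Math. Soc. \textbf{36} (2023), 291--310.

\bibitem{CL} J.~Chuang and A.~Lazarev, \emph{Rank functions on triangulated categories}, J. Reine Angew. Math. \textbf{781} (2021), 127--164.

\bibitem{FH} Y.~F\'elix and S.~Halperin, \emph{Rational L.-S. category and its applications}, Trans. Amer. Math. Soc. \textbf{273} (1982), 1--37.

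\bibitem{FHJLT} Y.~F\'elix, S.~Halperin, C.~Jacobsson, C.~L\"ofwall and J.-C. Thomas, \emph{The radical of the homotopy Lie algebra}, Amer. J. Math. \textbf{110} (1988), 301--322.

\bibitem{Ge} A.~Gerko, \emph{On the structure of the set of semidualizing complexes}, Illinois J. Math. \textbf{48} (2004), 965--976.

\bibitem{He} J.~Herzog, \emph{Homological properties of the module of differentials}, with an appendix by B.~Briggs and S.~B. Iyengar, in: Commutative Algebra: The Mathematical Legacy of Wolmer V. Vasconcelos, De Gruyter.

\bibitem{Qu} D.~Quillen, \emph{On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. \textbf{17}, Amer. Math. Soc., 1970, 65--87.

\bibitem{Sc} T.~Sch\"urg, \emph{Quillen's finiteness conjecture for the cotangent complex in positive characteristic}, arXiv:2610.03208.

\bibitem{Bass} \emph{Exponential growth of Bass numbers over local rings}, arXiv:2612.28548.

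\bibitem{Loop} \emph{Exponential growth in the homology of free loop spaces}, arXiv:2612.37517.

\end{thebibliography}

\end{document}
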